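\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\de}{\partial}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ocy}{\omega_{{\rm CY},t}}
\newcommand{\ts}{\widetilde{S}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Complete Calabi-Yau bubbles]{Complete Calabi-Yau bubbles in intermediate complex structure limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

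\begin{abstract}
We study the Ricci-flat K\"ahler metrics on Calabi-Yau hypersurfaces near an intermediate complex structure limit, outside the generic region. After multiplication by an explicit power of $|\log|t||$, they subconverge smoothly on the regular locus of the central fiber to complete Calabi-Yau metrics. Every other noncompact stratum of the central fiber also appears, at its own scale, as a complete Calabi-Yau factor of a pointed limit.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_t$ be a polarized family of compact Calabi-Yau $n$-folds which degenerates as $t\to0$, and let $\ocy$ be the Ricci-flat K\"ahler metrics given by Yau's theorem \cite{Ya}. A basic question is how the central fiber is reflected in these metrics. The answer depends on the dimension $m$ of the essential skeleton. If the central fiber is a Calabi-Yau variety with canonical singularities, then $m=0$ and the metrics converge smoothly on its regular locus \cite{RZ}. If $m>0$, the diameter grows like $|\log|t||^{\frac12}$ \cite{LT1}, and the volume leaves the regular locus and concentrates near the deepest strata.

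The standard examples with $0<m<n$, called intermediate complex structure limits, are the hypersurfaces
\[
X_t=\{F_0F_1\cdots F_m+tF=0\}\subset M .
\]
Here $M$ is a Fano $(n+1)$-fold with $-K_M=(d_0+\dots+d_m)L$, the $d_i$ are positive integers, and the polarization is $L$. The sections $F_i\in H^0(M,d_iL)$ and $F\in H^0(M,-K_M)$ are generic, so that the divisors $E_i=\{F_i=0\}$ and $\{F=0\}$ are smooth and transverse. The skeleton is the standard simplex $\Delta\subset\R^{m+1}$. Put
\[
T=-\log|t|^2,\qquad x_i=-\log|F_i|^2,\qquad \mathbf{x}=(x_0,\dots,x_m).
\]
Li \cite{Li} proved that the Calabi-Yau potential is $Tv(\mathbf{x}/T)+o(T)$, where the convex function $v$ solves an optimal transport problem on $\Delta$. Li-Tosatti \cite{LT2} improved this to an asymptotic formula for the metric on the generic region. That region lies over the interior of $\Delta$, and inside $M$ it shrinks to the deepest stratum $Y=E_0\cap\dots\cap E_m$. All the other strata of $X_0$, including the regular locus, lie over $\de\Delta$, where the transport problem degenerates. Our goal is to find the metric limits there.

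The main result is the following.

\begin{theorem}\label{main}
Let $0<m<n$. Every sequence $t\to0$ has a subsequence along which the metrics $T^{\frac mn}\ocy$ converge smoothly on compact subsets of the regular locus of $X_0$. The limit is a complete Ricci-flat K\"ahler metric on each of the components $E_i\setminus\bigcup_{j\neq i}E_j$.
\end{theorem}

This is a special case of a result for all strata. For a nonempty proper subset $I\subset\{0,\dots,m\}$, put
\[
l=|I|-1,\qquad s=m-l,\qquad N=n-l,\qquad \alpha=1+\frac sN\in(1,2).
\]
The stratum $U_I=\bigcap_{i\in I}E_i\setminus\bigcup_{j\notin I}E_j$ is the complement, in a Fano $N$-fold, of an anticanonical divisor with $s$ components. It has a holomorphic volume form $\Omega_I$ with logarithmic poles, and the exhaustion function $\rho=\sum_{j\notin I}x_j$. The gradient of $v|_\Delta$ is a continuous vector $(p_0,\dots,p_m)$, defined modulo $(1,\dots,1)$. We say that a point of $\Delta$ lies on a \emph{wall} if $\max_ip_i$ is attained more than once there.

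\begin{theorem}\label{main2}
{\rm (a)} No vertex of $\Delta$ lies on a wall. Hence every open face of $\Delta$ contains a nonempty open set of points off the walls.

{\rm (b)} Let $\xi^*$ be a point off the walls in the open face spanned by $I$. Let $t\to0$ along a sequence, and let $o_t\in X_t$ converge in $M$ to a point of $U_I$, with $\mathbf{x}(o_t)/T\to\xi^*$. After unwrapping a collapsing $l$-torus and passing to a subsequence, $(X_t,T^{\frac sN}\ocy,o_t)$ converges smoothly to the product of a flat $\C^l$ with $(U_I,dd^c\psi)$. The K\"ahler metric $dd^c\psi$ is complete, and for some $c,C>0$,
\[
(dd^c\psi)^N=c\,i^{N^2}\Omega_I\wedge\ov{\Omega_I},\qquad C^{-1}\rho^\alpha-C\leq\psi\leq C\rho^\alpha+C .
\]
\end{theorem}

The convergence takes place in explicit holomorphic coordinates, described in Section \ref{coord}. Without unwrapping, the pointed Gromov-Hausdorff limit is $\R^l\times U_I$.

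\begin{rmk}
For $m=1$, the appearance of the complete metrics of Tian-Yau \cite{TY} at the two ends of $\Delta$ was proved by Sun-Zhang \cite{SZ}, following work of Hein-Sun-Viaclovsky-Zhang \cite{HSVZ} on K3 surfaces. Tian-Yau bubbles also occur in other degenerations of K\"ahler-Einstein metrics \cite{BG,LLV}. For $s=2$, complete Calabi-Yau metrics on $U_I$ were constructed by Collins-Li \cite{CL}, and for general $s$ the expected asymptotic model was found by Collins-Tong-Yau \cite{CTY}. The proofs in \cite{HSVZ,SZ} glue known models. We instead prove a priori estimates for $\ocy$, and use no existence theorem on $U_I$.
\end{rmk}

The difficulty is the range of scales. The error $o(T)$ in Li's theorem says nothing where $\rho\ll T$, and we need to reach $\rho\sim1$. We do this by a De Giorgi type iteration, in the spirit of \cite{LT2}. The blow-up limits are now optimal transport maps from an orthant to a half-space, and the danger is that their sections slowly become more and more eccentric. The monotonicity formula of Collins-Tong \cite{CT} does not exclude this, because small errors accumulate over $\log T$ scales. We perturb their formula by a linear vector field, and find that it becomes uniformly strict on eccentric sections, with a gain proportional to $n-m$. The same inequality keeps the walls away from the vertices.

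Along a face of positive dimension, we show that the holomorphic vector fields generating the collapsing torus have almost constant length, up to the stratum itself. This step uses the theorem of Li-Tosatti. An approximate K\"ahler quotient by the torus then reduces the problem to the previous one. Completeness of the limit comes from a gradient estimate for the potential.

\begin{rmk}
Two questions are not answered here. We do not treat points on the walls, where by \cite{SZ} one expects bubbles of Taub-NUT type. We also do not prove that $dd^c\psi$ is unique, which is why the statements involve subsequences.
\end{rmk}

\section{Setup}

\subsection{The limiting potential}\label{known}
Let $k=n-m=N-s\geq1$ and $dd^c=\frac{i}{2\pi}\de\ov\de$. Fix a Hermitian metric on $L$ with $|F|,|F_i|\leq1$, whose curvature $\omega_M$ is K\"ahler and restricts to a Ricci-flat metric on $Y$. Then $x_i\geq0$ and $dd^cx_i=d_i\omega_M-[E_i]$, and $\sum_{i=0}^mx_i\geq T$ on $X_t$. The manifold $Y$ is connected by the Lefschetz theorem. For real vectors, $|\cdot|$ is the $\ell^1$ norm.

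Let $\Delta_i^\vee=\{p\in\R_{\leq0}^{m+1}:p_i=0,\ \sum d_jp_j\geq-1\}$. We identify $\Delta^\vee=\bigcup_i\Delta^\vee_i$ with the simplex $\{w\geq0\}\subset\R^{m+1}/\R(1,\dots,1)$, where
\[
w(p)=1+\sum_{j=0}^md_j\big(p_j-\max_ip_i\big).
\]
Let $v$ be a convex function on $\Delta$ whose gradient pushes Lebesgue measure to a constant multiple of $w^kdp$ on $\Delta^\vee$. It is extended to $\R^{m+1}$ by
\begin{equation}\label{ext}
v(\xi)=\max_{p\in\Delta^\vee}\big(\pr p\xi-v^*(p)\big),\qquad v^*(p)=\max_{\xi\in\Delta}\big(\pr p\xi-v(\xi)\big).
\end{equation}
We use the following four results.

\smallskip
(A) (\cite[Proposition 6.13]{Li}) We have $\ocy=\omega_M+dd^c\varphi_t$, with
\[
\ve_t:=\sup_{X_t}|\varphi_t/T-v(\mathbf{x}/T)|\to0 .
\]

(B) (\cite{LT1,BJ}) The metrics $g_t=T^{-1}\ocy$ have bounded diameter. Their normalized volume measures $\mu_t$, pushed forward by $\mathbf{x}/T$, converge to the Lebesgue probability measure on $\Delta$.

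(C) (\cite[Theorem 1.1]{LT2}) Let $\mathcal K$ be a compact set in the interior of $\Delta$ on which $p_0$ is the only largest coordinate of $\nabla v$, and use $\xi_1,\dots,\xi_m$ as coordinates on $\Delta$. Where $(x_1,\dots,x_m)/T\in\mathcal K$, the metric $\ocy$ equals $\omega_M+Tdd^cv(\mathbf{x}/T)$ up to a relative error $o(1)$. In particular, the $g_t$-distance between two points lying over the ends of a segment in $\mathcal K$ is at most a universal multiple of its length for $D^2v$, plus $o(1)$.

(D) (\cite[Theorem 1.1 and Section 3]{JS}) Since both measures are doubling, $v$ is $C^1$ and strictly convex on the closed simplex, and $\nabla v:\Delta\to\Delta^\vee$ is a homeomorphism with inverse $\nabla v^*$. Thus $v|_\Delta$ has exactly one subgradient in $\Delta^\vee$ at each point. Its sections have the engulfing property, which we use in the form
\[
\mathcal D(\xi,\xi')\leq C\big(\mathcal D(\xi,\xi'')+\mathcal D(\xi',\xi'')\big),
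\]
where $\mathcal D(\xi,\xi')=v(\xi')-v(\xi)-\pr{\nabla v(\xi)}{\xi'-\xi}$.

\subsection{Local coordinates}\label{coord}
Fix $I$ and $\xi^*$ as in Theorem \ref{main2}(b). Number the divisors so that $p^*=\nabla v(\xi^*)=(0,-b_1,\dots,-b_m)$ with all $b_i>0$. Since $\xi^*\in\de\Delta$, (D) gives $w(p^*)=0$, that is $\sum d_ib_i=1$. Also $\xi_0^*>0$, since otherwise lowering $p_0^*$ would give a second subgradient at $\xi^*$ with $w\geq0$. So we may assume that $I=\{0,s+1,\dots,m\}$. We write $U=U_I$ and $x=(x_1,\dots,x_m)$, and use $\xi=(\xi_1,\dots,\xi_m)$ as coordinates on $\Delta$. Put
\[
u(\xi)=v(1-|\xi|,\xi)+\pr b\xi+v^*(p^*),\qquad \Phi_t=\varphi_t+\pr bx+Tv^*(p^*).
\]
Then $u=\mathcal D(\xi^*,\cdot)$ vanishes only at $\xi^*$, $\nabla u(\xi^*)=0$, and $dd^c\Phi_t=\ocy$ outside $E_1\cup\dots\cup E_m$. For each small $\ve>0$, as $t\to0$,
\begin{equation}\label{macro}
\begin{cases}
\Phi_t=Tu(x/T)+o(T)&\text{if }|x/T-\xi^*|\leq\ve,\\
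\Phi_t\geq c_\ve|x-T\xi^*|&\text{otherwise.}
\end{cases}
\end{equation}
Indeed, let $v_0(\xi)$ be the maximum in \eqref{ext} taken over $\Delta_0^\vee$ only. For $\xi_0\geq1-|\xi|$ we have $v_0(\xi)\leq v(\xi_0,\xi)\leq v(1-|\xi|,\xi)$, with equality for $\xi\in\Delta$ near $\xi^*$. The convex function $v_0+\pr b\cdot$ on $\R^m_{\geq0}$ therefore has a strict minimum at $\xi^*$, and \eqref{macro} follows from (A).

The variety $M\setminus(E_1\cup\dots\cup E_s)$ is affine and contains $U$ as a smooth closed subvariety. Embed it in an affine space and split the normal sequence of $U$ algebraically. Projection along the normal spaces gives a holomorphic retraction $\Pi$ onto $U$. The finitely multivalued functions $f_i=F_i/F_1^{d_i/d_1}$, $i\in I$, are coordinates on its fibers. These data are semialgebraic. By the {\L}ojasiewicz inequality there is $C$ such that this coordinate system is defined where $\min_{i\in I}x_i\geq C(1+\rho)$, and its first two derivatives and those of its inverse are at most $e^{C(1+\rho)}$.

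The equation of $X_t$ reads $f_0=tG/(f_{s+1}\cdots f_m)$, with $G$ obeying the same bounds. Where $|x/T-\xi^*|\leq\ve$, the functions $f_i$ and $t/(f_{s+1}\cdots f_m)$ are $O(e^{-cT})$, with $c>0$ independent of $\ve$, while $\rho\leq\ve T$. For small $\ve$ we can therefore solve for $f_0$. Put
\[
\zeta_a=-\log f_{s+a},\qquad y_a=\zeta_a+\ov{\zeta_a}=x_{s+a}-\frac{d_{s+a}}{d_1}x_1,\qquad 1\leq a\leq l .
\]
Then $(\zeta,\Pi)$ identifies the part of $X_t$ over a small neighborhood of $\xi^*$ biholomorphically with the corresponding part of a flat $(\C^*)^l$-bundle over $U$. The monodromy is finite, and acts by imaginary translations of $\zeta$. On this set $x_j=x_j\circ\Pi+O(e^{-cT})$ for $j\leq s$, together with derivatives in $\zeta$. We will not distinguish $x_j$ from $x_j\circ\Pi$. The residue formula gives, for the holomorphic volume form of $X_t$,
\begin{equation}\label{vol}
\Omega_t=(1+O(e^{-cT}))\,d\zeta_1\wedge\dots\wedge d\zeta_l\wedge\Omega_I,
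\end{equation}
and $\ocy^n=(c'+o(1))T^{-m}i^{n^2}\Omega_t\wedge\ov{\Omega_t}$ with $c'>0$.

The convergence in Theorem \ref{main2}(b) is with respect to $\Pi$ and
\[
\ti\zeta=T^{\frac\alpha2-1}(\zeta-\zeta(o_t)).
\]
It holds on compact subsets of $\C^l\times\ti U$, where $\ti U\to U$ is a finite cover killing the monodromy, and the limit is pulled back from $\C^l\times U$. If $l=0$ no cover is needed.

\subsection{Model case}\label{model}
In Sections \ref{mono} and \ref{blow} the letters $x,\xi,d$ denote vectors in $\R^s$. Thus $x=(x_1,\dots,x_s)$ maps $U$ to $\Sigma=\R^s_{\geq0}$, $\rho=|x|$, and $d=(d_1,\dots,d_s)$. Let $\Sigma_a=\{\xi\in\Sigma:|\xi|\leq a\}$ and $\de_d=\sum d_i\de_i$. Let $E$ be the closure of $U$, with the K\"ahler form $\omega_0=(d_1+\dots+d_s)\omega_M$, which equals $dd^c\rho$ on $U$. For a smooth function $f$ on $\Sigma$,
\begin{equation}\label{ddc}
dd^cf(x)=(\de_df)\,\omega_M+\frac i{2\pi}\sum f_{ij}\,\de x_i\wedge\ov\de x_j .
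\end{equation}
So $f(x)$ is psh if $f$ is convex and $\de_df\geq0$, and $\pr qx$ is pluriharmonic if $q\perp d$.

Let $\mu$ be the multiple of $i^{N^2}\Omega_I\wedge\ov{\Omega_I}$ for which $r^{-s}(x/r)_*\mu$ converges to Lebesgue measure on $\Sigma$ as $r\to\infty$. It is comparable to $e^\rho\omega_0^N$. The model problem is to find the growth of psh functions with $(dd^c\phi)^N$ close to $\mu$. The natural rescaling is $\phi\approx r^\alpha f(x/r)$, since $N(\alpha-1)=s$.

\section{Monotonicity inequality}\label{mono}

In this section $w$ is a minimum of finitely many linear functions on $\R^s$ which is positive somewhere, $\mathcal C=\{w\geq0\}$, and $\nu$ is a positive multiple of $w_+^kdp$. Then $\nu$ is homogeneous of degree $N$, and $\nu(p+B)\geq\nu(B)$ for $p\in\mathcal C$. Let $u$ be any continuous convex function on a neighborhood of $\Sigma_a$ in $\Sigma$ such that
\begin{equation}\label{ot}
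\begin{gathered}
u(0)=0\leq u,\qquad u>0\ \text{ on }\{|\xi|=a\},\\
(1-\delta)|B|\leq\nu(\de u(B))\leq(1+\delta)|B|\quad\text{for Borel sets }B\subset\{|\xi|<a\},
\end{gathered}
\end{equation}
where $0\leq\delta\leq\frac12$. Subgradients are taken relative to $\Sigma_a$, and $B$ may meet $\de\Sigma$, so \eqref{ot} includes a boundary condition. Constants, including those implicit in $\approx$, depend only on $\nu$ unless indicated.

Let $u^*(p)=\max_{\Sigma_a}(\pr p\xi-u)$, so $u^*(0)=0\leq u^*$. For small $h>0$ put
\[
S_h=\{u\leq h\},\quad S_h^*=\{p\in\mathcal C:u^*(p)\leq h\},\quad Z_i=\max_{S_h}\xi_i,\quad Z=\max_{S_h}|\xi| .
\]
By convexity $S_{2h}\subset2S_h$ and $S^*_{2h}\subset2S_h^*$. By \eqref{ot}, $\nabla u\in\mathcal C$ almost everywhere, so $u=\sup_{p\in\mathcal C}(\pr p\cdot-u^*(p))$. Convexity along rays then gives
\begin{equation}\label{polar}
\begin{gathered}
\{p\in\mathcal C:\pr p\cdot\leq h\text{ on }S_h\}\subset S_h^*,\\
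\{\xi\in\Sigma_a:\pr\cdot\xi\leq h\text{ on }S^*_h\}\subset S_h .
\end{gathered}
\end{equation}
Define $P(\xi)=\pr\xi{\nabla u(\xi)}$, $P^*(p)=\pr p{\nabla u^*(p)}$, and
\[
J(h)=\int(h-P)_+\,d\xi,\qquad\Theta(h)=h^{-1-\frac{sN}{s+N}}J(h).
\]
Over $\{|\xi|<a\}$ the maps $\nabla u$ and $\nabla u^*$ are inverse almost everywhere. They identify $P$ with $P^*$, and $d\xi$ with $\nu$ up to a factor $1\pm\delta$. Since $u(\xi)\leq P(\xi)\leq u(2\xi)$, and likewise for $u^*$, we get
\begin{equation}\label{comp}
|S_h|\approx\nu(S_h^*)\approx J'(h)\approx J(h)/h .
\end{equation}
The first lemma is a form of Caffarelli's estimates for sections \cite{Ca}.

\begin{lemma}\label{bal}
We have $|\pr p\xi|\leq Ch$ and $w(p)\leq Ch/Z$ for $\xi\in S_h$, $p\in S_h^*$. Moreover
\begin{equation}\label{fat}
C^{-1}\big(|S_h|/Z^s\big)^N\leq\Theta(h)^{s+N}\leq C\big(|S_h|/Z^s\big)^k .
\end{equation}
\end{lemma}

\begin{proof}
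Fix $p\in S_h^*$. Young's inequality gives $\pr p\cdot\leq2h$ on $S_h$. The set $B=\frac14(p+S_h^*)\subset\frac12S_h^*$ has $\nu(B)\geq4^{-N}\nu(S^*_h)$. For $q\in B$ and $\xi=\nabla u^*(q)$ we have $u(\xi)\leq P^*(q)\leq h$, and
\[
\tfrac14\pr p\xi\geq u^*(q)-u^*(q-p/4)\geq-h/4 .
\]
By \eqref{ot} and \eqref{comp}, the slab $\{-h\leq\pr p\cdot\leq2h\}$ thus contains a definite fraction of the volume of the convex body $S_h$. Hence $\pr p\cdot$ has oscillation at most $Ch$ on $S_h$, which proves the first claim.

Since $u^*$ is nondecreasing in each variable, $p-cw(p)e_i\in S_h^*$ for a small $c>0$. The first claim then gives $w(p)Z_i\leq Ch$. By John's lemma it also gives $|S_h||S_h^*|\leq Ch^s$. Together with \eqref{polar}, we obtain
\[
C^{-1}(h/Z)^N\leq\nu(S_h^*)\leq C(h/Z)^kh^s/|S_h| .
\]
Finally $\Theta^{s+N}\approx h^{-sN}|S_h|^N\nu(S_h^*)^s$ by \eqref{comp}.
\end{proof}

The case $\tau=\delta=0$ of the next lemma is an integrated form of the monotonicity formula of \cite{CT}. Linear vector fields are used in \cite{CFT} to obstruct homogeneous transport maps. Here they give a quantitative gain without homogeneity.

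\begin{lemma}\label{ineq}
Let $\Lambda$ be an orthogonal projection with $\pr{\Lambda p}{\nabla w(p)}\leq0$ almost everywhere. Let $h$ be small, with $|\{P=h\}|=0$. Suppose that
\begin{equation}\label{hyp}
\begin{gathered}
|S_h||S_h^*|\geq\kappa^{-1}h^s,\qquad\Lambda S_h\subset\kappa(S_h-S_h),\\
|(\Lambda\xi)_i|\leq\ve Z_i\quad\text{on }S_h\cap\{\xi_i=0\},\quad 1\leq i\leq s .
\end{gathered}
\end{equation}
Then for $0\leq\tau\leq1$,
\[
\frac{d\log\Theta}{d\log h}\leq-\frac{2k\rk\Lambda}{(s+N)^2}\,\tau+C_\kappa(\tau^2+\tau\ve+\delta).
\]
If $\delta=0$, then $\Theta$ is nonincreasing, without assuming \eqref{hyp}.
\end{lemma}

\begin{proof}
All integrals are over $\{P<h\}$ with respect to $d\xi$, or over $\{P^*<h\}$ with respect to $\nu$. Put $W=\int P=hJ'-J$ and $Q=\int\pr{\Lambda\xi}{\nabla u}$. Define $J^*,W^*,Q^*$ in the same way from $u^*$. They differ from $J,W,Q$ by at most $C_\kappa\delta J$.

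Suppose first that $u$ and $u^*$ are smooth. Since $\nabla P=\nabla u+D^2u\,\xi$, the divergence theorem for $(h-P)_+\xi$ and $(h-P)_+\Lambda\xi$ gives
\[
\int D^2u(\xi,\xi)=sJ-W,\qquad\int D^2u(\Lambda\xi,\xi)=(\rk\Lambda)J-Q+O(\ve J).
\]
The error is the flux through $\de\Sigma$, where we used that $S_{2h}\cap\{\xi_i=0\}$ has area at most $C|S_h|/Z_i$. The divergence of $p$ with respect to $\nu$ is $N$, and that of $\Lambda p$ is at most $\rk\Lambda$. Hence
\[
\int D^2u^*(p,p)=NJ^*-W^*,\qquad\int D^2u^*(\Lambda p,p)\leq(\rk\Lambda)J^*-Q^* .
\]
We claim that also
\begin{equation}\label{second}
\int D^2u(\Lambda\xi,\Lambda\xi)+\int D^2u^*(\Lambda p,\Lambda p)\leq C_\kappa J .
\end{equation}
Choose linear coordinates in which $S_h-S_h$ is comparable to the unit ball, and the dual coordinates for $p$. On the domains of integration, $\xi$, $\Lambda\xi$, $p/h$ and $\Lambda p/h$ are then bounded by $C_\kappa$, by \eqref{hyp} and Lemma \ref{bal}. Along each coordinate line $\de_iu$ is monotone, and it is bounded by $Ch$ on $\{P<h\}$. So $\int\tr D^2u\leq Ch$, which bounds the first term. The same argument bounds the second term by $C_\kappa h^{s+1}\sup_{S^*_{2h}}(d\nu/dp)$. This is at most $C_\kappa h\,\nu(S_h^*)$, because $h^s\leq C_\kappa|S_h^*|$ and $w$ is concave. This proves \eqref{second}.

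Put $V=N\xi-\tau\Lambda\xi$ and $V^*=sp+\tau\Lambda p$. Adding up, and using $N-s=k$,
\begin{equation}\label{upper}
\begin{split}
\int D^2u(V,V)+\int D^2u^*(V^*,V^*)\leq{}&sN(s+N)J-(s^2+N^2)W\\
&-2\tau k\big((\rk\Lambda)J-Q\big)\\
&+C_\kappa(\tau^2+\tau\ve+\delta)J .
\end{split}
\end{equation}
In general, we mollify $u$ and $u^*$ separately, using only translations into $\Sigma$ for $u$. On the set $\{P<h\}$ of a mollified function, the point still lies in $S_{2h}$ and the gradient in $S_{2h}^*$, and dually. So each estimate above still applies. First and second derivatives converge almost everywhere. By dominated convergence and Fatou's lemma, \eqref{upper} holds for the Alexandrov Hessians.

Finally, expand $u(\xi+\theta V)+u^*(p+\theta V^*)\geq\pr{\xi+\theta V}{p+\theta V^*}$ to second order in $\theta$, at $p=\nabla u(\xi)$. Almost everywhere this gives
\[
D^2u(V,V)+D^2u^*(V^*,V^*)\geq2\pr V{V^*}=2sNP+2(\tau k-\tau^2)\pr{\Lambda\xi}p .
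\]
Integrate and compare with \eqref{upper}. The terms $2\tau kQ$ cancel, and
\[
(s+N)^2\,W/J\leq sN(s+N)-2\tau k\rk\Lambda+C_\kappa(\tau^2+\tau\ve+\delta).
\]
This is the result, as $\frac{d\log\Theta}{d\log h}=\frac WJ-\frac{sN}{s+N}$. For $\tau=\delta=0$ we did not use \eqref{hyp}.
\end{proof}

\begin{theorem}\label{round}
Let $w(p)=\pr dp$. There are $\delta_0,K_1>0$, depending only on $\nu$, such that every solution of \eqref{ot} with $\delta\leq\delta_0$ satisfies
\[
K_1^{-1}|\xi|^\alpha\leq u(\xi)\leq K_1|\xi|^\alpha
\]
in a neighborhood of the origin, which may depend on $u$.
\end{theorem}

\begin{proof}
By \eqref{polar}, $S_h^*$ contains half of the polar body of $h^{-1}(S_h-S_h)$, so $|S_h||S_h^*|\geq C^{-1}h^s$. It also contains $\frac h{Z_i}e_i$ and $\frac h{Z_i}(e_i-\frac{d_i}{d_j}e_j)$. Lemma \ref{bal} then gives $Z_j\leq CZ_i$, so all $Z_i\approx Z$.

Let $\ell$ be maximal with $\Sigma_\ell\subset S_h$. By \eqref{polar} there is $p\in S_h^*$ with $|p|\geq h/\ell$. By Lemma \ref{bal}, $C^{-1}\ell^s\leq|S_h|\leq C\ell Z^{s-1}$. Thus $\Theta(h)$ is small if and only if $\ell/Z$ is small, by \eqref{fat}.

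Suppose that $\ell/Z$ is small. Since $0\leq\pr dp\leq Ch/Z$, the projection $q$ of $p$ to $d^\perp$ satisfies $|q|\geq h/(2\ell)$, and $|\pr q\cdot|\leq Ch$ on $S_h$. Let $\Lambda$ be the projection onto $\R q$. Then $\pr{\Lambda\,\cdot}d=0$, and $|\Lambda\xi|\leq C\ell$ on $S_h$. So \eqref{hyp} holds with $\kappa=C$ and $\ve=C\ell/Z$. Fix $\tau$ small, and then $\delta_0$ and $c_0>0$ much smaller. Lemma \ref{ineq} gives
\[
\frac{d\log\Theta}{d\log h}\leq-c<0\quad\text{for almost every small $h$ with }\Theta(h)\leq c_0 .
\]
As $\Theta$ is locally Lipschitz, $\Theta(h)\geq c_0$ for all sufficiently small $h$. For these $h$ we have $\Theta\approx1$, $\ell\approx Z$ and $Z^s\approx|S_h|\approx h^{s/\alpha}$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(a)]
Consider the vertex $\xi_0=1$. Use the coordinates $\xi_1,\dots,\xi_m$ and the dual coordinates $p_i-p_0$, and let $g$ be the gradient of $v$ at the vertex. Any vector below $g$ is a subgradient there, so by (D) it lies outside $\Delta^\vee$. If $\max g_i>0$, then lowering the largest entries of $g$ would increase the weight. Hence $g\leq0$ and $\sum d_ig_i=-1$. We must show that $\mathcal I=\{i:g_i=0\}$ is empty.

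For small $p$, the function $w$ of Section \ref{known} takes at $g+p$ the value
\[
w_{\mathcal I}(p)=\sum_{i=1}^md_ip_i-(d_0+\dots+d_m)\max\big(0,\max_{i\in\mathcal I}p_i\big).
\]
By (D), the function $v$ minus its tangent plane at the vertex satisfies \eqref{ot} for small $a$, with $s=m$, $\delta=0$ and $w=w_{\mathcal I}$. Then $\Theta$ is nonincreasing, so it stays bounded below as $h\to0$. By \eqref{fat}, $|S_h|\geq cZ^m$, where constants now depend on $v$.

Let $\Lambda$ be the projection onto the coordinates in $\mathcal I$. The last bound and \eqref{polar} give \eqref{hyp}, with $\kappa$ independent of $h$ and $\ve=0$. Also
\[
\pr{\Lambda p}{\nabla w_{\mathcal I}}=\sum_{i\in\mathcal I}d_ip_i-(d_0+\dots+d_m)\max\big(0,\max_{i\in\mathcal I}p_i\big)\leq0 .
\]
If $\mathcal I\neq\emptyset$, Lemma \ref{ineq} with $\tau$ small shows that $\Theta(h)\to\infty$ as $h\to0$. This contradicts \eqref{fat}.
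\end{proof}

\section{Blow up argument in the model case}\label{blow}

We return to Section \ref{model}, and take
\[
\nu=\frac{N!}{k!}\,d_1\cdots d_s\,(L^N\cdot E)\,\pr dp_+^k\,dp .
\]
Let $\delta_0\leq\frac12$ be given by Theorem \ref{round}. A smooth psh function $\phi$ on $\{\rho\leq3r\}\subset U$ is called \emph{$K$-admissible at scale $r$} if there are $\sigma\geq K^{-1}$ and $\tau\in[K^{-1},1]$ such that:
\begin{enumerate}
\item[(i)] $(1-\delta_0)\mu\leq(dd^c\phi)^N\leq(1+\delta_0)\mu$ and $0\leq\phi\leq Kr^\alpha$;
\item[(ii)] $\phi\geq\sigma r^\alpha$ on $\{\rho=r\}$, and $\phi\leq\frac18\sigma\tau r^\alpha$ on $\{\rho\leq\tau r\}$;
\item[(iii)] $\phi\geq K^{-1}r^\alpha$ on $\{\tau r/4\leq\rho\leq r\}$;
\item[(iv)] the convex hull of $x(\{\phi=0,\ \rho\leq r\})$ meets the line $\R d$.
\end{enumerate}
The last condition fixes the freedom to add pluriharmonic functions $\pr qx$.

\begin{theorem}\label{growth}
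If $\phi$ is $K$-admissible at a scale $r\geq1$, then on $\{\rho\leq r\}$,
\[
C^{-1}\rho^\alpha-C\leq\phi\leq C\rho^\alpha+C ,
\]
where $C$ depends on $K$ but not on $r$.
\end{theorem}

We need three lemmas to identify the blow-up limits. The pluripotential theory that we use can be found in \cite{GZ}.

\begin{lemma}\label{cpt}
Let $r_j\to\infty$, and let $\phi_j$ be continuous and psh on $\{\rho<3r_j\}$, with $0\leq\phi_j\leq Kr_j^\alpha$. After passing to a subsequence, there is a continuous convex function $u$ on $\Sigma_2$ with $\de_du\geq0$, such that $R_j=r_j^{-\alpha}\phi_j-u(x/r_j)$ satisfies
\[
\limsup_j\sup_{\rho\leq2r_j}R_j\leq0,\qquad r_j^{-s}\int_{\rho\leq2r_j}|R_j|\,d\mu\to0 .
\]
\end{lemma}

\begin{proof}
Take finitely many charts $(z,z')\in\mathbb D_2^s\times\mathbb D_2^k$ of $E$, in which $E_i$ is $\{z_i=0\}$ and $x_i=-\log|z_i|^2+O(1)$, and whose unit polydiscs cover $Y$. Let $u_j(\xi)$ be the maximum of $r_j^{-\alpha}\phi_j$ over the sets $\{-\log|z_i|^2=r_j\xi_i,\ z'\in\ov{\mathbb D}{}^k_1\}$ in all the charts. These functions are convex, by Hadamard's theorem. A subsequence converges locally uniformly in the interior of $\Sigma_3$. The limit $u$ is bounded and convex, so it extends continuously to the simplex.

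The functions $F_i^{d_1}/F_1^{d_i}$, $2\leq i\leq s$, are holomorphic on $U$. Their common level set through a point $o$ is affine of positive dimension, and on it $x\in x(o)+\R d$. By the maximum principle, for $\theta>0$ there is $o'$ with
\[
x(o')=x(o)+\theta r_jd,\qquad\phi_j(o')\geq\phi_j(o),
\]
as long as this value of $x$ is in the domain. For large $j$ the point $o'$ lies in one of the unit polydiscs. This gives $\de_du\geq0$, and letting $\theta\to0$ it gives the upper bound for $R_j$.

Let $\xi_j\to\xi$ in the interior of $\Sigma_2$, and rescale each $z_i$ by $e^{r_j\xi_{j,i}/2}$. The rescaled charts exhaust $(\C^*)^s\times\mathbb D_2^k$. The psh functions $r_j^{-\alpha}\phi_j-u(\xi)$ have $\limsup\leq0$ locally uniformly. Along a subsequence, their maximum over a fixed compact set tends to zero in one chart. By Hartogs' lemma and the maximum principle, they tend to zero in $L^1_{\rm loc}$ in that chart. The same argument then applies in each chart that overlaps it on $Y$, and so in all charts, as $Y$ is connected. Hence the integral of $|R_j|\,d\mu$ over $x^{-1}(r_j\xi+[0,1]^s)$ tends to zero, locally uniformly for interior $\xi$. Sum over unit cubes, and use the boundedness of $R_j$ near the boundary.
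\end{proof}

\begin{lemma}\label{barrier}
Let $r\geq1$, and let $\phi,G$ be continuous and psh near $\{\rho\leq r\}$. Suppose that $(dd^c\phi)^N\leq2\mu$, and $\phi\geq G$ on $\{\rho=r\}$. Put $O=\{\phi<G,\ \rho<r\}$. Then on $\{\rho\leq r\}$,
\[
\phi\geq G-Cr(1+\mu(O))^{1/N}.
\]
\end{lemma}

\begin{proof}
By Ko{\l}odziej's theorem \cite{Ko} there is a continuous $\omega_0$-psh function $\chi$ on $E$ with $\sup\chi=0$ and
\[
\lambda^N(\omega_0+dd^c\chi)^N=2\cdot1_O\,\mu+\omega_0^N ,
\]
where $1\leq\lambda^N\leq C(1+\mu(O))$. Write $(\omega_0+dd^c\chi)^N=f\omega_0^N$, so that $f\leq Ce^r$.

We claim that $\chi\geq-Cr$. By the uniform Skoda inequality, $O_1=\{\chi<-C_1r\}$ has volume at most $Ce^{-cC_1r}$. For $C_1$ large, $f1_{O_1}$ therefore has small $L^2$ norm. Solve $(\omega_0+dd^c\chi_1)^N=(f1_{O_1}+c_1)\omega_0^N$ with $c_1>0$ and $\sup\chi_1=0$. Then $\chi_1\geq-C$ by \cite{Ko}. The open set $\{\chi<\chi_1-C_1r\}\subset O_1$ has zero volume by the comparison principle, so it is empty. This proves the claim.

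Now $G'=G+\lambda(\rho-r+\chi)\leq G$ is psh, and $(dd^cG')^N\geq(dd^c\phi)^N+\omega_0^N$ on $O$. The comparison principle gives $\phi\geq G'$.
\end{proof}

\begin{lemma}\label{limit}
In Lemma \ref{cpt}, suppose that $R_j\to0$ uniformly on $\{\rho\leq ar_j\}$, where $a\leq1$. Then, weakly on $\{\xi\in\Sigma:|\xi|<a\}$,
\[
r_j^{-s}(x/r_j)_*(dd^c\phi_j)^N\to\nu(\de u(\cdot)).
\]
\end{lemma}

\begin{proof}
First let $\phi_j=r_j^\alpha f(x/r_j)$, with $f$ smooth and convex and $\de_df\geq0$. For $\mathcal I\subset\{1,\dots,s\}$, let $d\xi_{\mathcal I}$ be Lebesgue measure on the face spanned by $e_i$, $i\in\mathcal I$. Integration in polar coordinates around $\bigcap_{\mathcal I}E_i$ gives
\[
r^{-|\mathcal I|}(x/r)_*\Big(\omega_M^{N-|\mathcal I|}\wedge\bigwedge_{i\in\mathcal I}\tfrac{\sqrt{-1}}{2\pi}\de x_i\wedge\ov\de x_i\Big)\to(L^N\cdot E)\prod_{i\in\mathcal I}d_i\ d\xi_{\mathcal I}.
\]
These limits are mutually singular. So when we take the $N$-th power of \eqref{ddc}, the terms which mix different index sets tend to zero, by the Cauchy-Schwarz inequality. The limit is
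\[
\sum_{\mathcal I}\frac{N!\,(L^N\cdot E)}{(N-|\mathcal I|)!}\prod_{i\in\mathcal I}d_i\ (\de_df)^{N-|\mathcal I|}\det(f_{ij})_{i,j\in\mathcal I}\,d\xi_{\mathcal I}.
\]
On the face $\mathcal I$, the subgradients of $f$ are the $p$ with $p_i=f_i$ for $i\in\mathcal I$ and $p_i\leq f_i$ otherwise. Integrating the density of $\nu$ in the latter variables shows that this sum is $\nu(\de f(\cdot))$.

In general, approximate $u$ uniformly by such $f$. Then $\nu(\de f(\cdot))\to\nu(\de u(\cdot))$, since subgradients in $\{\pr dp\geq0\}$ are locally bounded. Let $\chi$ be a smooth test function and $\beta=\sum(1+\xi_i)^2$. By \eqref{ddc}, $\pm dd^c\chi(x/r)\leq C_\chi dd^c\beta(x/r)$. Integrating by parts as in the Chern-Levine-Nirenberg inequality, with nested cutoffs of this type, we obtain
\[
r_j^{-s}\Big|\int\chi(x/r_j)\Big((dd^c\phi_j)^N-\big(dd^c\,r_j^\alpha f(x/r_j)\big)^N\Big)\Big|\leq C\big(\|u-f\|_\infty+o(1)\big).
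\]
Here $C$ depends only on $\chi$ and $K$, because the mass of $(dd^c\,r^\alpha\beta(x/r))^N$ on $\{\rho\leq r\}$ is $O(r^s)$ by the first case.
\end{proof}

\begin{proposition}\label{step}
There is $K_0$ such that for every $K$ there is $\eta>0$ with the following property. If $\phi$ is $K$-admissible at a scale $r\geq\eta^{-1}$, then it is $K_0$-admissible at some scale $r'\in[\eta r,r/2]$, and $\phi\geq K_0^{-1}r'^\alpha$ on $\{r'\leq\rho\leq r\}$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $\phi_j$ with $\eta_j\to0$ and $r_j\to\infty$. We may assume that their parameters converge to $\sigma,\tau$. Let $u$ be given by Lemma \ref{cpt}. Then $0\leq u\leq\sigma\tau/8$ on $\Sigma_\tau$, and $u\geq K^{-1}$ where $\tau/4\leq|\xi|\leq1$.

Let $\ell$ be a tangent plane of $u$ at an interior point of $\Sigma_{\tau/2}$. Its slope satisfies $p_i\leq\sigma/4$ and $\pr dp\geq0$, and so $\ell\leq\sigma/2$ on $\Sigma_1$. For $\ve>0$, apply Lemma \ref{barrier} to $G=r_j^\alpha(\ell(x/r_j)-\ve)$. The boundary condition holds by (ii), and $\mu(O)=o(r_j^s)$ by Lemma \ref{cpt}. Hence $\phi_j\geq G-o(r_j^\alpha)$. The maximum of finitely many such planes is within $\ve$ of $u$ on $\Sigma_{\tau/2}$. Therefore $R_j\to0$ uniformly on $\{\rho\leq\tau r_j/2\}$.

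By (iii) and (iv), the convex set $\{u=0\}$ meets $\R d$. Since $\de_du\geq0$, we get $u(0)=0$. By (i) and Lemma \ref{limit}, $u$ satisfies \eqref{ot} with $a=\tau/2$ and $\delta=\delta_0$. Theorem \ref{round} gives a small $\theta>0$ with $K_1^{-1}|\xi|^\alpha\leq u\leq K_1|\xi|^\alpha$ on $\Sigma_{3\theta}$. By convexity, $u\geq K_1^{-1}\theta^\alpha$ for $|\xi|\geq\theta$.

Let $\sigma_0=(2K_1)^{-1}$, and choose $\tau_0$ with $16K_1\tau_0^{\alpha-1}\leq\sigma_0$. By uniform convergence and (iii), for large $j$ the conclusion holds for $\phi_j$, with $r'=\theta r_j$, parameters $\sigma_0,\tau_0$, and a constant $K_0$ depending only on $K_1$ and $\alpha$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Iterating Proposition \ref{step} gives scales $r=r_0>r_1>\cdots$, with bounded ratios, the last of which is bounded in terms of $K$. On $\{r_{j+1}\leq\rho\leq r_j\}$ we have $K_0^{-1}r_{j+1}^\alpha\leq\phi\leq\max(K,K_0)r_j^\alpha$. Inside the last scale, $0\leq\phi\leq C$.
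\end{proof}

\section{Estimates along the faces}\label{faces}

We return to $X_t$, with the notation $u,\Phi_t,x,\zeta,y$ of Section \ref{coord}. This section is needed only when $l>0$. Put
\[
S_h=\{u\leq h\}\subset\Delta,\qquad\ts_h=\{x/T\in S_h\}\subset X_t .
\]
Balls, gradients and averages refer to $g_t$ and $\mu_t$. We take $h$ small, and then $t$ small depending on $h$. The constants depend on neither. We use the volume comparison, mean value, weak Harnack and Cheng-Yau gradient estimates for nonnegative Ricci curvature, see e.g. \cite{PL}.

\begin{lemma}\label{balls}
For $z\in\ts_h$ we have $B(z,\sqrt h)\subset\ts_{Ch}$ and $\ts_h\subset B(z,C\sqrt h)$.
\end{lemma}

\begin{proof}
For $p\in\Delta^\vee$, put $\Psi_p=T^{-1}(\varphi_t-\pr p{\mathbf{x}})+v^*(p)+\ve_t$. By (A), $\Psi_p\geq0$. Also $dd^c\Psi_p\leq g_t$ as currents on $X_t$, because $p\leq0$ and $\sum d_ip_i\geq-1$. By the weak Harnack inequality, the average of $\Psi_p$ over any ball $B(z,\varrho)$ is at most $C(\Psi_p(z)+\varrho^2)$.

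Let $z'\in B(z,\sqrt h)$. By density we may assume that it lies on no $E_i$. Let $p'$ attain the maximum defining $v(\mathbf{x}(z')/T)$, and put $\xi'=\nabla v^*(p')\in\Delta$. Then $\Psi_{p'}(z')\leq2\ve_t$, and $\Psi_{p^*}(z)\leq2h$. So $\Psi_{p^*}+\Psi_{p'}\leq Ch$ on half of $B(z,\sqrt h)$. By (B) and volume comparison, this half has measure at least $ch^n$, and therefore contains a point where $\mathbf{x}/T$ is $o(1)$-close to some $\xi''\in\Delta$. Thus $\mathcal D(\xi^*,\xi'')+\mathcal D(\xi',\xi'')\leq Ch$, and $\xi'\in S_{Ch}$ by (D).

In particular $p'$ is near $p^*$, where the only constraint defining $\Delta_0^\vee$ is $w\geq0$. The first order condition at the maximum gives $x(z')/T=\xi'-\theta(d_1,\dots,d_m)$, with $\theta\geq0$ and $\theta w(p')=0$. If $w(p')=0$, then $\xi'\in\de\Delta$, so one of $\xi_1',\dots,\xi'_s$ vanishes. As $x\geq0$, we get $\theta=0$ in all cases. This proves the first inclusion.

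For the second, choose a compact convex subset of the interior of $S_{Ch}$ whose complement in $S_{Ch}$ has measure much smaller than $ch^n$. Every ball $B(z,\sqrt h)$ with $z\in\ts_h$ contains a point over this subset. By the Cauchy-Schwarz inequality and (D), a segment $[\xi,\xi']$ in it has $D^2v$-length at most $(\mathcal D(\xi,\xi')+\mathcal D(\xi',\xi))^{1/2}\leq C\sqrt h$. We conclude by (C).
\end{proof}

Since $|S_{2h}|\leq2^m|S_h|$, the estimates on balls now give, for functions $f$ on $\ts_{Ch}$,
\begin{align}
\sup_{\ts_h}f&\leq C\avg_{\ts_{Ch}}f&&\text{if $f\geq0$ is subharmonic},\label{mv}\\
\avg_{\ts_h}f&\leq C\inf_{\ts_h}f&&\text{if $f\geq0$ is superharmonic},\label{wh}\\
\sup_{\ts_h}|\nabla f|&\leq Ch^{-\frac12}\avg_{\ts_{Ch}}|f|&&\text{if $f$ is harmonic}.\label{cy}
\end{align}
If the Laplacian of $f$ and its gradient tend to zero as $t\to0$, then \eqref{cy} holds with an error $o(1)$.

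The Hermitian matrix
\[
A_t=\Big(T\frac{\de^2\Phi_t}{\de\zeta_a\de\ov{\zeta_b}}\Big)
\]
is a universal multiple of the Gram matrix of the holomorphic vector fields $T\de/\de\zeta_a$.

\begin{proposition}\label{tang}
For some $h_0>0$ we have $|\nabla(y/T)|\leq C$ on $\ts_{h_0}$. There is a constant real positive definite matrix $A$ such that
\[
\lim_{h\to0}\limsup_{t\to0}\sup_{\ts_h}|A_t-A|=0 .
\]
\end{proposition}

\begin{proof}
The functions $y_a/T$ are bounded and pluriharmonic, so the first claim follows from \eqref{cy}. It implies $A_t\geq C^{-1}$.

Near $\xi^*$ we use affine coordinates $(\eta,\xi')\in\R^l\times\R^s_{\geq0}$, centered at $\xi^*$, which correspond to $y/T$ and $(x_1,\dots,x_s)/T$. The vector $(d_1,\dots,d_m)$ becomes $(0,d)$, and $\de_du=w(\nabla v)\geq0$. By the first claim and Lemma \ref{balls}, $|\eta|\leq C\sqrt h$ on $S_h$.

Fix $e\in\R^l$. The function $f_t=A_t(e,e)$ is subharmonic, by the Bochner formula. Integrate by parts along the fibers of $\Pi$, using \eqref{macro} and \eqref{vol}. This shows that $f_t$ has bounded integral, so it is bounded on $\ts_{h_0}$ by \eqref{mv}. It also shows that $f_t$ converges weakly to $u_{\eta\eta}(e,e)$ after pushing forward to $\Delta$. In particular $u_{\eta\eta}\leq C$, and hence $|u_\eta|^2\leq Cu$ near $\xi^*$.

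The number $\Gamma(h)=\limsup_t\sup_{\ts_h}f_t$ is monotone in $h$, so it has a limit as $h\to0$. Applying \eqref{wh} to $\sup_{\ts_{Ch}}f_t-f_t$ gives
\[
\avg_{S_h}\big|\Gamma(Ch)-u_{\eta\eta}(e,e)\big|\leq C\big(\Gamma(Ch)-\Gamma(h)\big)\to0 .
\]
Thus there is a real positive definite matrix $A$ with
\begin{equation}\label{mean}
\avg_{S_h}|u_{\eta\eta}-A|\to0\quad\text{as }h\to0 .
\end{equation}

It remains to turn \eqref{mean} into a pointwise estimate on $X_t$. Let $B_h$ be the projection of $S_h$ to $\R^s$, and let the affine map $L_h$ put it in John position. Set
\[
u_h(\eta,\xi')=h^{-1}u(\sqrt h\,\eta,L_h^{-1}\xi'),\qquad\xi'\in L_hB_h .
\]
The bounds above give $0\leq u_h\leq C(1+|\eta|^2)$ for $|\eta|\leq c/\sqrt h$. Along a sequence $h\to0$, the bodies $L_hB_h$ converge to a body $B_\infty$, and $u_h$ converges in the interior of $\R^l\times B_\infty$ to a convex function $u_\infty$. We may also assume that the unit vectors $d_h$ in the direction of the image of $d$ converge to some $d_\infty$. By \eqref{mean},
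\[
u_\infty=\tfrac12\pr{A\eta}\eta+\pr\eta{\gamma(\xi')}+u_\infty(0,\xi')
\]
for some map $\gamma$. Since this is convex in $\xi'$ for every $\eta\in\R^l$, the map $\gamma$ is affine. Since it is nondecreasing along $d_\infty$ for every $\eta$, the map $\gamma$ is constant along $d_\infty$.

Now $\de_\eta u_h\to A\eta+\gamma$ almost everywhere, and boundedly for bounded $\eta$. Approximate $\gamma$ by affine maps which are constant along $d_h$, and scale back. For every $\ve>0$ we obtain an arbitrarily small $h$ and an affine map $\ell$, with values in $\R^l$, such that
\[
\de_\eta\ell=A,\qquad\de_d\ell=0,\qquad\avg_{S_h}|u_\eta-\ell|\leq\ve\sqrt h .
\]

Consider $H=\de\Phi_t/\de\zeta-\ell(x/T)$ on $\ts_h$. The second term is pluriharmonic. The Laplacian of the first is a universal multiple of the divergence of $T\de/\de\zeta$. By \eqref{vol} this divergence is holomorphic and exponentially small, and by \eqref{cy} its gradient is also exponentially small. On each fiber of $\Pi$, in the coordinates $\zeta/T$, the function $\Phi_t/T-u$ is $o(1)$ and has bounded Laplacian. Hence $\de\Phi_t/\de\zeta=u_\eta(x/T)+o(1)$ uniformly.

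Thus \eqref{cy} gives $|\nabla H|\leq C\ve+o(1)$ on $\ts_{h/C}$. The vector fields $T\de/\de\ov\zeta$ have bounded length, and $T\de H/\de\ov\zeta=A_t-A+o(1)$. So $|A_t-A|\leq C\ve+o(1)$ on $\ts_{h/C}$.
\end{proof}

\section{Higher order estimates near the strata}

We now prove Theorem \ref{main2}(b). Put
\[
\phi_t=T^{\alpha-1}\Phi_t,\qquad\omega_t=dd^c\phi_t=T^{\frac sN}\ocy,\qquad\ti y=2\,\mathrm{Re}\,\ti\zeta .
\]
The complex Hessian of $\phi_t$ in $\ti\zeta$ is $A_t$. By \eqref{vol}, $\omega_t^n$ is $1+o(1)$ times a fixed multiple of the product of $\mu$ with Lebesgue measure in $\ti\zeta$. We allow ourselves to add to $\phi_t$ pluriharmonic functions $\pr{q_t}x+c_t$, with $q_t=o(T^{\alpha-1})$ and $c_t=o(T^\alpha)$. This does not affect \eqref{macro}.

Let $\delta\ll\delta_0$. By Proposition \ref{tang}, $|A_t-A|\leq\delta$ near a set $\{|\eta|\leq\ve_2,\ \rho\leq4\ve_1T\}$. We work on this set, and put $r=\ve_1T$. Let $\ov\phi_t$ be the average of $\phi_t$ over the $l$-torus. On each fiber of $\Pi$, the difference $\phi_t-\ov\phi_t$ has mean zero on the tori, is $O(T^\alpha)$, and has Laplacian $O(T^{\alpha-2})$ in $\zeta$, on a region of width comparable to $T$. The Green kernel of $\R^l\times(S^1)^l$ on such functions decays exponentially. Hence
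\begin{equation}\label{inv}
|\phi_t-\ov\phi_t|\leq CT^{\alpha-2}\leq1 .
\end{equation}
The function $\ov\phi_t$ is convex in $y$, and $\nabla u(\xi^*)=0$. So after an allowed modification, its minimum on the fiber through $o_t$ is at $\ti y=0$.

Let $\psi_t$ and $\ov\psi_t$ be the fiberwise minima of $\phi_t$ and $\ov\phi_t$, as functions on $\{\rho\leq4r\}\subset U$. We take $\ve_1\ll\ve_2$, so that the minima are attained in the interior of the fibers. If $l=0$, all four functions coincide.

\begin{proposition}\label{c0}
After an allowed modification of $\phi_t$, on $\{\rho\leq r\}$ we have
\[
C^{-1}\rho^\alpha-C\leq\psi_t\leq C\rho^\alpha+C .
\]
\end{proposition}

\begin{proof}
As in Kiselman's minimum principle \cite{Ki}, $\ov\psi_t$ is smooth, and $dd^c\ov\psi_t$ is the Schur complement of the fiber block in $dd^c\ov\phi_t$. By concavity of $\det^{1/n}$, averaging preserves the lower bound for the volume form. Thus
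\[
(dd^c\ov\psi_t)^N\geq(1-C_1\delta)c_1\mu,
\]
where $c_1>0$ is determined by \eqref{vol} and $\det A$.

On the other hand, take a fiberwise minimum point of $\phi_t$, and a local holomorphic section of $\Pi$ through it which is $\omega_t$-orthogonal to the fiber there. The restriction of $\phi_t$ to this section touches $\psi_t$ from above. Its complex Hessian at that point is again a Schur complement, so its Monge-Amp\`ere measure there is at most $(1+C_1\delta)c_1\mu$.

We combine these two properties in one function. Choose a smooth increasing function $G$ on $\R$ with $|G-1|\leq\delta_0$, $G(0)\leq1-C_1\delta$ and $G(1)>1+C_1\delta$. On $\{\rho\leq r_1\}$, where $r_1\in(3r,4r)$ is a regular value, solve
\[
(dd^c\chi_t)^N=G(\chi_t-\ov\psi_t)\,c_1\mu,\qquad\chi_t=\ov\psi_t\ \text{ on the boundary}.
\]
Since $\ov\psi_t$ is a smooth strictly psh subsolution, there is a smooth psh solution $\chi_t\geq\ov\psi_t$, by \cite{GL}. At an interior maximum of $\chi_t-\psi_t$ we have $G(\chi_t-\ov\psi_t)\leq1+C_1\delta$, so $\chi_t\leq\ov\psi_t+1$ there. By \eqref{inv}, $|\chi_t-\psi_t|\leq2$ everywhere.

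By \eqref{macro}, $T^{-\alpha}\chi_t$ is uniformly $o(1)$-close to $u_0((x_1,\dots,x_s)/T)$, where $u_0(\xi')=\min_\eta u(\eta,\xi')$. This function is convex, positive away from the origin, and $o(|\xi'|)$ at the origin. Choose $q_t\in\R^s$, $q_t\perp d$, to maximize the concave function
\[
q\mapsto\min_{\rho\leq3r}\Big(\chi_t-\sum_{j\leq s}q_jx_j\Big).
\]
The maximum is at least $-o(T^\alpha)$. As $u_0=o(|\xi'|)$, this forces $q_{t,j}\leq o(T^{\alpha-1})$ for all $j$, and so $q_t=o(T^{\alpha-1})$.

Subtract $\sum q_{t,j}x_j$ and the minimum value from both $\chi_t$ and $\phi_t$. The first order condition for $q_t$ is then exactly condition (iv) of admissibility for $\chi_t$. Conditions (i)--(iii) hold for $c_1^{-1/N}\chi_t$ at scale $r$, with $K$ independent of $t$, by the equation and the properties of $u_0$. Theorem \ref{growth} completes the proof.
\end{proof}

By Proposition \ref{c0} and \eqref{macro}, after adding a fixed constant we have
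\[
\phi_t\geq1+\rho\quad\text{on all of }X_t\setminus(E_1\cup\dots\cup E_m).
\]
Moreover $\phi_t-\sum_{i=1}^m\beta_ix_i$ is smooth on $X_t$, with $\beta_i=(b_i+o(1))T^{\alpha-1}\to\infty$. We can therefore use the maximum principle globally. The first estimate below is Yau's Schwarz lemma. The computation for the second is of the type used in \cite{Bl}.

\begin{lemma}\label{c2}
Let $\theta_t=2/\min_i\beta_i$ and $|\de\phi_t|^2=\phi_t^{i\ov j}\,\de_i\phi_t\,\de_{\ov j}\phi_t$. Then
\[
\tr_{\omega_t}\omega_0\leq Ce^{C\phi_t},\qquad|\de\phi_t|^2\leq(n+2)\,\phi_t\,e^{\theta_t\phi_t}.
\]
\end{lemma}

\begin{proof}
The Chern-Lu inequality for the inclusion $X_t\to(M,\omega_0)$ gives, for a constant $B$ depending only on $\omega_0$,
\[
\tr_{\omega_t}dd^c\big(\log\tr_{\omega_t}\omega_0-B(\phi_t-\rho)\big)\geq\tr_{\omega_t}\omega_0-Bn .
\]
The function in parentheses tends to $-\infty$ along $E_1\cup\dots\cup E_m$. At its maximum $\tr_{\omega_t}\omega_0\leq Bn$. Since $\phi_t-\rho\geq0$, the first estimate follows.

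For the second, drop the index $t$ and put $S=|\de\phi|^2$ and $\Box=\phi^{i\ov j}\de_i\de_{\ov j}$. Since $\Box\phi=n$ and the metric is Ricci-flat, in normal coordinates
\[
\Box S=n+\sum|\phi_{ij}|^2,\qquad\de_jS=\sum_i\phi_{ij}\phi_{\ov i}+\phi_j .
\]
Let $\gamma(\phi)=-\log\phi-\theta\phi$. As $S=O(\sum_{i\geq1}e^{x_i})$ for fixed $t$, the function $\log S+\gamma(\phi)$ tends to $-\infty$ along the divisor. At its maximum $\de_jS=-\gamma'S\phi_j$, so $\sum|\phi_{ij}|^2\geq(1+\gamma'S)^2$. Therefore
\[
0\geq\Box(\log S+\gamma(\phi))\geq\frac{n+1}S+(n+2)\gamma'+\gamma''S .
\]
This gives $S\leq(n+2)\phi(1+\theta\phi)$ at that point, so the maximum is at most $\log(n+2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(b)]
On any set $\{\phi_t\leq K\}$, the function $\rho$ is bounded and $x/T\to\xi^*$. By Lemma \ref{c2} and the first claim of Proposition \ref{tang}, $\omega_t$ is bounded below there by a positive multiple of
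\[
\omega^{\rm ref}=\sum_ai\,d\ti\zeta_a\wedge d\ov{\ti\zeta_a}+\Pi^*\omega_0 .
\]
The two volume forms are comparable, so the two metrics are uniformly equivalent on $\{\phi_t\leq K\}$.

We check that these sets exhaust $\C^l\times\ti U$. For $z\in U$, let $\ti y_t(z)$ be the minimum point of $\ov\phi_t(\cdot,z)$. By Proposition \ref{c0} and \eqref{inv},
\[
\phi_t\leq C\big(1+\rho^\alpha+|\ti y-\ti y_t(z)|^2\big).
\]
Hence $dd^c\ov\phi_t$ is equivalent to $\omega^{\rm ref}$ along the graph of $\ti y_t$, locally uniformly in $z$. Differentiating the equation $\de\ov\phi_t/\de\ti y=0$ shows that $\ti y_t$ is locally uniformly Lipschitz. It vanishes at $\Pi(o_t)$, so it is locally bounded, and so is $\phi_t$.

The Evans-Krylov and Schauder estimates now give a subsequence of $\phi_t$ which converges smoothly on compact sets to the potential $\phi$ of a Ricci-flat K\"ahler metric. By \eqref{inv}, $\phi$ is a function of $(\ti y,z)\in\R^l\times U$. By Proposition \ref{tang} its Hessian in $\ti y$ is $A$. So
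\[
\phi=\tfrac12\pr{A(\ti y-f(z))}{\ti y-f(z)}+\psi(z),
\]
where $f=\lim\ti y_t$, and $\psi=\lim\psi_t$ satisfies the bounds of Proposition \ref{c0}.

We claim that $f=0$. The holomorphic vector fields $\de/\de\ti\zeta_a$ have constant length, so they are parallel by the Bochner formula. The $(1,0)$-forms dual to their conjugates are the components of $A(d\ti\zeta-\de f)$, and these are therefore holomorphic. So $f$ is pluriharmonic, and
\[
dd^c\phi=\frac i{2\pi}\sum A_{ab}\,(d\ti\zeta_a-\de f_a)\wedge\ov{(d\ti\zeta_b-\de f_b)}+dd^c\psi .
\]
By Proposition \ref{tang} the forms $d\ti\zeta_a$ have globally bounded length. Hence $i\de f_a\wedge\ov\de f_a\leq C\,dd^c\psi$ on $U$. For $R\geq1$ we get
\[
\int_{\rho<R}i\de f_a\wedge\ov\de f_a\wedge\omega_0^{N-1}\leq C\int_{\rho<R}dd^c\psi\wedge\omega_0^{N-1}\leq CR^{\alpha-1}=o(R).
\]
For the second inequality, note that $\max(\psi,CR^{\alpha-1}(\rho-R))$ equals $\psi$ on $\{\rho\leq R\}$, and equals its second argument near $\{\rho=2R\}$. Extended by that argument, it defines a closed positive current on $E$ in the class $CR^{\alpha-1}[\omega_0]$. Now any negative power in the Laurent expansion of $\de f_a$ along a component of $E\setminus U$ would make the left side at least $cR$. So $\de f_a$ extends to a holomorphic $1$-form on the Fano manifold $E$, and it vanishes. As $f$ is zero at the base point, the claim follows.

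Thus the limit is the product of a flat metric on $\C^l$ with $dd^c\psi$, and $(dd^c\psi)^N=c_1\mu$. Since $\theta_t\to0$, Lemma \ref{c2} gives $|\de\psi|^2\leq(n+2)\psi$. So $\sqrt\psi$ is Lipschitz for the metric $dd^c\psi$. It is also proper, and hence the metric is complete.
\end{proof}

Finally, we deduce Theorem \ref{main}. For each $i$, choose a point of $U_{\{i\}}$ where $F\neq0$, and points $o_t\in X_t$ converging to it. Then $\mathbf{x}(o_t)/T$ tends to the $i$-th vertex, which is off the walls by Theorem \ref{main2}(a). We apply Theorem \ref{main2}(b), with $l=0$, $s=m$ and $N=n$, to each $i$ in turn.

\end{document}
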